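\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Per}{Per}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}

\title[CMC foliations that are not foliations by graphs]{CMC foliations of Euclidean space that are not foliations by graphs}
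\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\emergencystretch=3em

\begin{abstract}
Codimension one CMC foliations of $\R^{n+1}$ are minimal, and the known examples are obtained by translating an entire minimal graph. We prove that, for every $n\ge20$, there is a smooth foliation of $\R^{n+1}$ by properly embedded area-minimizing hypersurfaces none of which is a graph in any direction. In $\R^{21}$ we obtain a continuum of pairwise non-similar foliations in which each leaf crosses all of its translates. Hence the classification of CMC foliations of Euclidean space does not reduce to the Bernstein problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A smooth codimension one foliation of a Riemannian manifold $M^{n+1}$ is a \emph{CMC foliation} when the mean curvature $H$ is constant on each leaf. Different leaves may have different constants. Sampaio and da Silva \cite{SS2} proved that $|H|\le(n+1)\sqrt{K_0}$ if $M$ is complete and $\sec_M\ge-K_0$. In particular, CMC foliations of $\R^{n+1}$ are minimal. This had been shown by Meeks \cite{Me} for $n=2$, by Meeks, P\'erez, and Ros \cite{MPR} for $n\le4$, and in \cite{SS1} for all $n$. What remains in Euclidean space is to describe the minimal foliations.

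The following statement was raised as a problem by Solomon \cite{So} in 1986, for properly embedded leaves, and was conjectured in general in \cite[Conjecture 5.1]{MPR}.

\begin{conjecture}\label{conj}
For $n\le7$, the only CMC foliations of $\R^{n+1}$ are the families of parallel hyperplanes.
\end{conjecture}

It is known for $n\le6$ \cite{SS1} and open for $n=7$. The range $n\le 7$ is that of the Bernstein theorem \cite{Sims}. Call a foliation \emph{graphical} if its leaves are the translates, in a direction $\mathbf e$, of an entire minimal graph over $\mathbf e^\perp$. For $n\ge8$, the entire graphs of Bombieri, De Giorgi, and Giusti \cite{BDG} and of Simon \cite{Si89} give nonflat graphical foliations. As far as we know, every minimal foliation of Euclidean space constructed so far is graphical. This leads to a question that makes sense in all dimensions.

\begin{question}\label{q}
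Is every CMC foliation of $\R^{n+1}$ graphical?
\end{question}

A positive answer would imply Conjecture~\ref{conj}, and it would reduce the classification of CMC foliations to that of entire minimal graphs. We show that the answer is negative.

\begin{thmA}
For every sufficiently small $\delta>0$ there is a smooth function $\Phi_\delta\colon\R^{21}\to\R$ without critical points whose level sets are connected area-minimizing hypersurfaces with the following properties.
\begin{enumerate}
\item[\textup{(i)}] For every vector $\xi\neq0$, the function $\langle\nabla\Phi_\delta,\xi\rangle$ changes sign on every level set.
\item[\textup{(ii)}] For every vector $\xi\ne0$, every level set $L$ has points on both sides of $L+\xi$.
\item[\textup{(iii)}] The foliations defined by different values of $\delta$ are not similar.
\end{enumerate}
\end{thmA}

\begin{corollary}
For every $n\ge20$, there is a smooth foliation of $\R^{n+1}$ by properly embedded area-minimizing hypersurfaces none of which is a graph over a subset of a hyperplane.
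\end{corollary}
\begin{proof}
Take the leaves $L\times\R^{n-20}$. By (ii), such a leaf meets each of its translates. A graph in the direction $\mathbf e$ is disjoint from its translate by $\mathbf e$.
\end{proof}

We do not settle Conjecture~\ref{conj} for $n=7$, and Question~\ref{q} remains open for $7\le n\le19$. Theorem~A does show that no argument valid in all dimensions can reduce the conjecture to the Bernstein theorem by proving that the leaves are graphs.

\subsection{Strategy and organization}
We use an isoparametric minimizing cone $\C\subset\R^{20}$. Its Hardt--Simon foliation \cite{HS} consists of the level sets of a homogeneous function $h$ of degree $d=5.22\ldots$. In $\R^{20}\times\R$, the leaves are modelled on the hypersurfaces
\begin{equation}\label{eq:model}
h(x)=\delta\Big(y^3+y+\tau-\frac{3}{2+\sqrt{73}}\,|x|^2y\Big),\qquad \tau\in\R .
\end{equation}
The polynomial on the right corresponds to a Jacobi field of $\C\times\R$, which grows less than linearly because $d>3$. Its $y$-derivative is positive near the axis $\{x=0\}$, and this makes the leaves smooth. It is negative for $|x|\gg1+|y|$, and this prevents them from being graphs.

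The main difficulty is that no symmetry moves one leaf to another. A family of minimizers may have singular points and may leave gaps, and both must be excluded for all $\tau$ at once.

Several ideas come from earlier work. Simon's graphs \cite{Si89} correspond to a linear function of $y$ in \eqref{eq:model}. Sz\'ekelyhidi \cite{Sz} used Jacobi fields that are polynomial in $y$, slowly varying Hardt--Simon leaves, and homogeneous supersolutions to construct isolated singularities with cylindrical tangent cones. Related barriers appear in the Liouville theorem of Edelen and Sz\'ekelyhidi \cite{ES}. Our Lemma~\ref{lem:RG} and the Claim in the proof of Proposition~\ref{prop:min} are simple variants of tools from these two papers.

Section~\ref{sec:prelim} describes the cone and some supersolutions. Section~\ref{sec:barriers} constructs barriers and a minimizer between them. Section~\ref{sec:reg} proves that this minimizer is smooth and satisfies a maximum principle at infinity. Section~\ref{sec:proof} proves Theorem~A.

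\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and facts on minimizers}
Points of $\R^{21}$ are written $X=(x,y)\in\R^{20}\times\R$, and $\mathbf e_y$ is the last coordinate vector. We put
\[
r:=|x|,\qquad Z:=(1+r^2+y^2)^{1/2},\qquad s:=r/Z,\qquad |u|_k:=\sum_{j\le k}r^j|\nabla^ju| .
\]
The \emph{axis} is $\{r=0\}$. The Jacobi operator of a minimal hypersurface is $J=\Delta+|A|^2$. An open set is \emph{strictly mean convex} if its outer unit normal $N$ has positive divergence along the boundary. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. We use three standard facts.

\begin{itemize}
\item[(F1)] Sets $E$ that satisfy $\Per(E;B)\le\Per(F;B)+C|E\triangle F|$ whenever $E\triangle F\Subset B$ obey uniform density estimates in the ball $B$. They are locally compact for $L^1$ convergence, Hausdorff convergence of boundaries and convergence of perimeter. Where such a set is close to a half-space, its boundary is a $C^1$ graph, which is smooth and obeys Schauder estimates if it is minimal. The singular set of a minimizing boundary has codimension at least $7$. See \cite[Part III]{Ma}.
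\item[(F2)] If a stationary varifold of codimension one lies on one side of a connected smooth minimal hypersurface and touches it, then its support contains that hypersurface \cite{SW}.
\item[(F3)] If the regular parts of two locally minimizing boundaries in an open set are disjoint, then their supports are disjoint \cite{Si87}.
\end{itemize}

\subsection{The cone and its Hardt--Simon function}
The group $U(5)$ acts on $\Lambda^2\mathbb C^5=\R^{20}$. Its orbits in $\mathbb S^{19}$ form an isoparametric family with four principal curvatures and multiplicities $(4,5)$ \cite{HL}. Let $\theta\in[0,\pi/4]$ be the spherical distance from a suitable singular orbit. The volume of the orbits is proportional to $\sin^42\theta\cos^52\theta$, with logarithmic derivative
\[
\omega(\theta)=8\cot2\theta-10\tan2\theta .
\]
Let $\theta_0$ be the zero of $\omega$. Then $\omega'(\theta_0)=-72$, and $\C:=\{\theta=\theta_0\}$ is a minimal cone with $|A|^2=54/r^2$. Put
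\[
D:=\sqrt{73}=8.54\ldots,\qquad d:=\frac{19-D}2=5.22\ldots,\qquad d':=19-d,\qquad \gamma:=1-d .
\]
The roots of $\beta^2+19\beta+72$ are $-d$ and $-d'$. The next lemma is essentially known \cite{La,FK,HS}. We prove it because we need the precise behaviour near $\C$.

\begin{lemma}\label{lem:h}
There is a function $h=r^dg(\theta)\in C^2(\R^{20}\setminus\{0\})$, smooth off $\C$, such that $\nabla h\ne0$ and the level sets of $h$ are connected minimal hypersurfaces. The function $g$ is strictly increasing, and $g(\theta_0+T)=T+O(T^2)$.
\end{lemma}
\begin{proof}
Let a dot denote $d/d\log r$. An invariant hypersurface $\theta=\theta(r)$ is minimal if and only if
\begin{equation}\label{eq:ode}
\dot\theta=u,\qquad \dot u=(1+u^2)\big(\omega(\theta)-19u\big).
\end{equation}
There are smooth invariant minimal hypersurfaces $S_-$ and $S_+$ whose profile curves leave the rays $\theta=0$ and $\theta=\pi/4$ orthogonally \cite{FK}. At the initial points, minimality gives $u\theta\to5/19$ and $u(\pi/4-\theta)\to-6/19$ respectively, while $\omega\theta\to4$ and $\omega(\pi/4-\theta)\to-5$. So both trajectories start in the region $0<u/\omega<1/8$.

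This region is forward invariant. Indeed $\dot u=\omega$ where $u=0$, and where $u=\omega/8$ we have
\[
\Big(u-\frac\omega8\Big)^{\displaystyle\cdot}=\frac\omega8\Big(\frac{|\omega'|}8-11-\frac{11\omega^2}{64}\Big).
\]
The last factor is negative, because $|\omega'|=36+16\cot^22\theta+20\tan^22\theta\le76+\omega^2/4$. Hence $\theta$ is monotone along both trajectories, and they converge to $(\theta_0,0)$.

The eigenvalues of \eqref{eq:ode} at this point are $-d$ and $-d'$, and $2<d'/d<3$. By Poincar\'e's linearization theorem, there are analytic coordinates $(\zeta,\zeta')$ with $\dot\zeta=-d\zeta$, $\dot\zeta'=-d'\zeta'$ and $\theta-\theta_0=\zeta+\zeta'+O(\zeta^2+\zeta'^2)$. Since $72/8<d'$, neither trajectory lies in $\{\zeta=0\}$. So they are the curves $\zeta'=b_\pm|\zeta|^{d'/d}$, $\pm\zeta>0$. Together with the origin they form a $C^2$ curve, on which $\zeta=g(\theta)$ with $g\in C^2$ and $g'(\theta_0)=1$. The function $r^dg(\theta)$ is constant on the ends of $S_\pm$. Extend it so that it is $d$-homogeneous and constant on $S_\pm$.
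\end{proof}

The field $\nabla h/|\nabla h|$ calibrates $\C$, which is therefore area-minimizing.

From now on $h$ is regarded as a function on $\R^{21}$, equal to $0$ on the axis. Let $f:=1/|\nabla h|\approx r^\gamma$. It is a positive Jacobi field on each level set $L$ of $h$. With $\nabla_L$ the gradient along the level sets, define
\[
\Delta_hq:=f^{-1}\divg(f\nabla_Lq)=f^{-2}\divg_L(f^2\nabla_Lq)=f^{-1}J(fq).
\]
If $r^{1-d}|\nabla q|$ is small, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\divg\frac{\nabla(h-q)}{|\nabla(h-q)|}=-f\Delta_hq+O\Big(r^{1-2d}|\nabla q|\big(|\nabla q|+r|\nabla^2q|\big)\Big).
\end{equation}
On $\C\times\R$ we have $f=r^\gamma$, and $\Delta_h$ acts on functions of $(r,y)$ as
\[
\Delta_0:=\partial_r^2+\frac{1+D}r\,\partial_r+\partial_y^2 .
\]

\subsection{Supersolutions}

\begin{lemma}\label{lem:RG}
There are smooth positive functions $R$ and $G$ on $\R^{20}\setminus\{0\}$, homogeneous of degrees $1$ and $\gamma-1$ and equal to $r$ and $r^{\gamma-1}$ near $\C$, such that on every level set of $h$
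\[
\Delta_h\log R\ge c\,r^{-2},\qquad JG\le-c\,r^{-2}G,\qquad c>0 .
\]
\end{lemma}
\begin{proof}
On $\C$ we have $\Delta_h\log r=Dr^{-2}$ and $Jr^{\gamma-1}=-(D-1)r^{\gamma-3}$. By continuity, the inequalities hold for $r$ and $r^{\gamma-1}$ in a conical neighbourhood of $\C$. Thus, far out on $S_\pm$, the functions $k=-\log r$ and $k=r^{\gamma-1}/f$ satisfy $\Delta_hk<0$. They also satisfy $k'<0$, where the prime is the derivative with respect to arc length along the profile curve.

For invariant functions, $\Delta_hk=(f^2v)^{-1}(f^2vk')'$, where $v$ is the volume of the orbit. Extend $\Delta_hk$ over the remaining compact part of $S_\pm$ as a smooth negative invariant function whose integral against $f^2v$ equals the boundary flux $f^2vk'<0$. Integration extends $k$ to a smooth decreasing function on $S_\pm$ with $\Delta_hk<0$. Set $R=e^{-k}$ in the first case and $G=fk$ in the second, and extend by homogeneity.
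\end{proof}

\begin{lemma}\label{lem:b}
Let $0<\kappa<1$ and $0<j<D$. For small $c_0>0$, the function $b_{\kappa,j}:=Z^{-\kappa}+c_0r^{-j}Z^{j-\kappa}$ satisfies
\[
b_{\kappa,j}\approx Z^{-\kappa}s^{-j},\qquad |b_{\kappa,j}|_2\lesssim b_{\kappa,j},\qquad \Delta_0b_{\kappa,j}\le-c\,r^{-2}b_{\kappa,j}.
\]
\end{lemma}
\begin{proof}
We have $\Delta_0Z^{-\kappa}\le-\kappa(D+1-\kappa)Z^{-\kappa-2}$ and
\[
\Delta_0(r^{-j}Z^{j-\kappa})=r^{-j-2}Z^{j-\kappa}\big(-j(D-j)+O(s^2)\big).
\]
The second formula gives the last inequality for $s$ below a fixed constant. The first gives it for the other values of $s$, once $c_0$ is small.
\end{proof}

\section{Barriers and minimizers}\label{sec:barriers}

\subsection{Normalization}\label{subsec:norm}
Fix $\tau\in\R$ and let $\ell:=(1+|\tau|)^{1/3}$. After a dilation by $1/\ell$, equation \eqref{eq:model} becomes $h=\eps p$, where
\[
p:=P(y)-\frac{3r^2y}{D+2},\qquad P(y):=y^3+wy+t,
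\]
and $\eps=\delta\ell^{3-d}\le\delta$, $w=\ell^{-2}$, $t=\tau\ell^{-3}$. Note that $\Delta_0p=0$.

The pair $(w,t)$ lies in the compact set $\{w\ge0,\ w^{3/2}+|t|=1\}$. On this set, $P$ is increasing and its zero $y_*\in[-1,1]$ is simple. So we can fix $e\in(0,1/100)$ such that
\begin{equation}\label{eq:P}
P'\approx1\ \text{ for }|y-y_*|\le5e,\qquad |P|\approx(1+|y|)^3\ \text{ for }|y-y_*|\ge e/8 .
\end{equation}

In Sections~\ref{sec:barriers} and~\ref{sec:reg} we work in these coordinates. Constants do not depend on $\delta$ or $\tau$, and $\delta$ is as small as needed. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\delta$, uniformly in $\tau$ and $X$. Put
\[
\alpha:=\eps Z^{3-d}\le\delta,\qquad \Lambda:=(\eps Z^3)^{1/d},\qquad \vt:=(\Lambda/r)^d=\alpha s^{-d}.
\]
Thus $\vt$ bounds the angle between the model and $\C\times\R$, up to a constant, and $\Lambda$ is the distance from the axis at which $\vt$ stops being small.

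\subsection{An approximate solution}
The hypersurface $\theta=\theta_0+T(r,y)$ is minimal if and only if
\[
\cE(T):=r^{-18}\divg\Big(\frac{r^{20}\nabla T}{\sqrt{1+r^2|\nabla T|^2}}\Big)-\frac{\omega(\theta_0+T)}{\sqrt{1+r^2|\nabla T|^2}}=0,
\]
where the derivatives are taken in the $(r,y)$-plane. The set $\{\theta<\theta_0+T\}$ is strictly mean convex where $\cE(T)<0$. The linear part of $\cE$ is
\[
\cE_1T=r^2(T_{rr}+T_{yy})+20rT_r+72T=r^{2-d}\Delta_0(r^dT).
\]

\begin{lemma}\label{lem:U}
There is a function $U=U_{\eps,w,t}(r,y)$ such that, wherever $\vt$ is small,
\[
|U-\eps r^{-d}p|_4\lesssim\vt^2,\qquad |\cE(U)|_2\lesssim\vt^{21},\qquad \partial_tU=\eps r^{-d}(1+O(\vt)).
\]
Its construction commutes with dilations.
\end{lemma}
\begin{proof}
Give $r,y,w,t$ the weights $1,1,2,3$. Let $V_k$ be the space of functions $r^{-kd}Q$, where $Q$ is a polynomial in $r^2,y,w,t$ that is homogeneous of weight $3k$. We have
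\[
\cE_1(r^\beta y^j)=(\beta+d)(\beta+d')r^\beta y^j+j(j-1)r^{\beta+2}y^{j-2}.
\]
Since $d$ is irrational, no number $2i-kd$ with $k\ge2$ equals $-d$ or $-d'=d-19$. Hence $\cE_1$ is triangular and invertible on $V_k$ for $k\ge2$.

The operator $\cE$ is analytic in $T$, $r\nabla T$ and $r^2\nabla^2T$, and each of its monomials contains an even number of $y$-derivatives. So if $T_k\in V_k$, the coefficient of $\eps^k$ in $\cE(\sum\eps^jT_j)$ is $\cE_1T_k$ plus an element of $V_k$ determined by $T_1,\dots,T_{k-1}$. Start with $T_1=r^{-d}p$, solve successively for $T_2,\dots,T_{20}$, and let $U=\sum_{k\le20}\eps^kT_k$. The estimates follow from $|\eps^kT_k|_4\lesssim\vt^k$ and $|\eps^k\partial_tT_k|\lesssim\vt^kZ^{-3}$.
\end{proof}

\subsection{The barriers}
Let $\kappa:=\frac75(d-3)-3=0.119\ldots$ and
\[
\beta:=\eps^{7/5}Z^{-3}b_{\kappa,8}\approx\alpha^{7/5}s^{-8},\qquad \mu:=K(\Lambda/R)^a\approx\vt^{a/d},
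\]
where $K>1$ and $a\in(0,1/2)$ are fixed below. Put $s_1:=\alpha^{7/40}$ and $s_2:=\alpha^{1/10}$. Define
\begin{align*}
A_\pm&:=\{\theta<\theta_0+U\pm\vt\beta\}&&\text{in }\{s\ge s_1/2\},\\
I_\pm&:=\{h<\eps(P\pm Z^3\mu)\}&&\text{in }\{s\le2s_2\}.
\end{align*}

\begin{lemma}\label{lem:barriers}
For suitable $K$ and $a$, the sets $A_+$ and $I_+$ and the complements of $A_-$ and $I_-$ are strictly mean convex. Moreover, a set $\{r\le c\Lambda\}$ is contained in $I_+$ and disjoint from $I_-$.
\end{lemma}
\begin{proof}
For $s\ge s_1/2$ we have $\beta\lesssim1$ and $\vt\lesssim\alpha^{1-7d/40}\le\alpha^{0.08}$. Hence $\vt^{20}=o(1)\beta$. Since $\vt\beta=\eps^{12/5}r^{-d}b_{\kappa,8}$, Lemmas~\ref{lem:b} and~\ref{lem:U} give
\[
\pm\cE(U\pm\vt\beta)\le-c\,\vt\beta+C\vt^2\beta+C\vt^{21}<0 .
\]

Next choose $K$, independently of $a$, so that $\mu\ge1+2|P|Z^{-3}$ for $r\le\Lambda$. For such $r$, the functions $q_\pm:=\eps(P\pm Z^3\mu)$ satisfy $\pm q_\pm\ge\Lambda^d\mu/2$. As $|h|\lesssim r^d$, this proves the last assertion. It also shows that
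\begin{equation}\label{eq:C0}
\vt(1+\mu)\le C_0\quad\text{on }\partial I_\pm,
\end{equation}
with $C_0$ independent of $a$. (For $r\ge\Lambda$, the bound is immediate.) Differentiation gives
\[
r^{1-d}|\nabla q_\pm|+r^{2-d}|\nabla^2q_\pm|\le C\vt\big(a\mu+s(1+\mu)\big).
\]
If $a$ is small and $s\le a$, Lemma~\ref{lem:RG} gives
\[
\pm r^{2-d}\Delta_hq_\pm\le\vt\big(-c\,a\mu+Cs^2(1+\mu)\big).
\]
By \eqref{eq:taylor} and \eqref{eq:C0}, on $\partial I_\pm$ we get
\[
\pm r\divg\frac{\nabla(h-q_\pm)}{|\nabla(h-q_\pm)|}\ge\vt\big(c\,a\mu-Ca^2\mu-Cs^2(1+\mu)\big),
\]
with constants independent of $a$. Fix $a$ small. Since $s^2\le4\alpha^{1/5}$ and $\mu\gtrsim\alpha^{a/d}\ge\alpha^{1/10}$, the right-hand side is positive for small $\delta$.
\end{proof}

We now glue the two kinds of barrier. In the overlap $s_1/2\le s\le2s_2$ we have $A_\pm=\{h<H_\pm\}$, where
\begin{equation}\label{eq:H}
H_\pm=\eps P+\eps Z^3\big(\pm\beta+O(s^2+\vt)\big).
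\end{equation}
There $\mu=o(1)$ and $s^2+\vt=o(1)\mu$, so $\overline{A_-}\subset I_+$ and $\overline{I_-}\subset A_+$. Where $s\approx s_1$ we have $\beta\approx1$, so $I_+\subset A_+$ and $I_-\supset A_-$. Where $s\approx s_2$ we have $\beta\approx\alpha^{3/5}=o(1)\mu$, so these two inclusions are reversed.

Let $O_\pm$ equal $I_\pm$ on $\{s\le s_1\}$ and $A_\pm$ on $\{s\ge s_2\}$. In between, let $O_+=A_+\cap I_+$ and $O_-=A_-\cup I_-$. These sets are open, and $\overline{O_-}\subset O_+$.

\subsection{The minimizer}
Let $\eta:=1/1000$, $Y:=(1+y^2)^{1/2}$, $\alpha_y:=\eps Y^{3-d}$, and
\[
\rho(y):=Y\alpha_y^{\eta},\qquad\rho_1(y):=Y\alpha_y^{2\eta},\qquad \cA:=\{r\ge\rho_1(y)\},
\]
\[
K_j:=\{|y-y_*|<e/j,\ r<\rho_1(y)/2\}.
\]
On $\{r\ge\rho_1/2\}$ we have $s\gtrsim\alpha^{2\eta}$.

\begin{proposition}\label{prop:min}
There is an open set $E$ with $O_-\subset E\subset O_+$ that minimizes perimeter under compactly supported changes respecting these inclusions. Its boundary $\Sigma$ does not meet $\partial O_\pm$, and the following hold.
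\begin{enumerate}
\item[\textup{(P1)}] In $\{r\ge\rho_1/2\}$ we have $E=\{\theta<\theta_0+T\}$, where $T$ is a function on $\C\times\R$ with $|T-\eps r^{-d}p|_3\lesssim\vt\alpha^{1/2}$.
\item[\textup{(P2)}] In $\{r\le4\rho\}$ we have $\{h<\eps P-o(1)\eps Z^3\}\subset E\subset\{h<\eps P+o(1)\eps Z^3\}$.
\item[\textup{(P3)}] At each $X\in\Sigma\setminus K_8$ we have $\vt\lesssim1$. In the ball $B(X,cr)$, $\Sigma$ is the normal graph, over the level set of $h$ through $X$, of a function $u$ with $|u|_3\le r\min\{C\vt,o(1)\}$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:asym}
r\,|T-U|\lesssim\eps\,r^\gamma Z^{-\kappa}s^{-8}\qquad\text{in }\{r\ge\rho_1/2\}.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: Existence.} Minimize perimeter in larger and larger balls, among sets between $O_-$ and $O_+$ that equal $O_-$ outside the ball. Near $\partial A_\pm$ and $\partial I_\pm$, the normalized gradients of the defining functions have divergence $O(1/r)$, and $r\gtrsim\Lambda$. Replace an arbitrary competitor $F$ by $(F\cup O_-)\cap O_+$ and apply the divergence theorem to these fields. This shows that the minimizers satisfy the hypothesis of (F1), uniformly, in balls of radius $c(r+\Lambda)$ rescaled to unit size. A subsequence converges to the required set $E$, which satisfies the same hypothesis.

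Suppose that $\Sigma$ touches $\partial O_+$ at $X_0$. Near $X_0$ we then have $E\subset\{\Psi<0\}$, where $\Psi(X_0)=0$ and $\divg(\nabla\Psi/|\nabla\Psi|)>0$. The last inequality persists near $X_0$ for $\widetilde\Psi=\Psi-|X-X_0|^4$. By the divergence theorem, removing $\{\widetilde\Psi>-\lambda\}$ from $E$ near $X_0$, with $\lambda>0$ small, decreases the perimeter. This is impossible, and the same argument applies to $\partial O_-$. In particular, $\Sigma$ is locally minimizing.

\smallskip
\textit{Step 2: The region where $\vt$ is small.} Here the obstacles lie within distance $O(\vt r)$ of $\C\times\R$. By (F1), $\Sigma$ is a graph $\theta=\theta_0+T$ with $|T|_3\lesssim\vt$. For $s\ge s_2$ the obstacles give $|T-U|\le\vt\beta$, which implies \eqref{eq:asym}. Schauder estimates for $T-U$ and Lemma~\ref{lem:U} then give (P1).

\smallskip
\textit{Step 3: The region $r\lesssim\Lambda$.} Take $\delta_i\to0$ and arbitrary $\tau_i$ and $y_i$. Translate the corresponding sets by $(0,-y_i)$ and dilate them by $1/\Lambda(0,y_i)$. Along a subsequence, $P(y_i)/Y(y_i)^3\to P_0$ and the sets converge.

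\smallskip
\noindent\textit{Claim.} The limit is $\{h<P_0\}$.
\smallskip

The boundary $\Sigma_\infty$ of the limit is stationary, it is minimizing near the axis, and $|h-P_0|\le KR^{-a}$ on it. Suppose that $h_1:=\sup_{\Sigma_\infty}h>P_0$. Then $r$ is bounded along a maximizing sequence. After translating in $y$ and taking a further limit, we may assume that the supremum is attained.

If it is attained off the axis, then by (F2) $\Sigma_\infty$ contains the whole level set $\{h=h_1\}$. This contradicts $|h-P_0|\le KR^{-a}$. If it is attained only on the axis, then $h_1=0$, and $\Sigma_\infty$ meets $\C\times\R$ but not its regular part. This contradicts (F3). The infimum is treated in the same way. So $\Sigma_\infty\subset\{h=P_0\}$, and the obstacles determine which side belongs to the limit. The Claim follows.

Given $\vt_0>0$, the Claim gives (P2) where $\vt\ge\vt_0$. Where $\vt\le\vt_0$, the obstacles give the same inclusions with $o(1)$ replaced by $C\vt_0^{a/d}+o(1)$. Since $\vt_0$ is arbitrary, (P2) holds.

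If $|y-y_*|\ge e/8$ and $r\le4\rho$, then (P2) and \eqref{eq:P} give $|h|\gtrsim\eps Z^3$ on $\Sigma$, so $\vt\lesssim1$. At such heights $P_0\ne0$, so the limit in the Claim is smooth and the convergence is smooth by (F1). Together with Step~2, this proves (P3).
\end{proof}

\section{Regularity and a maximum principle}\label{sec:reg}

\subsection{Linear equations in the thin tube}
A linear second order operator $\cP$ on $\Sigma\setminus K_8$ is called \emph{nearby} if, after dilation by $1/r$ at each point, its coefficients differ from those of $J$ by at most $\min\{C\vt,o(1)\}$. By (P3) and Lemma~\ref{lem:RG}, for functions $B(r,y)$ and $k(y)>0$ we have
\begin{align}
\cP(r^\gamma B)&=r^\gamma\Delta_0B+O\big(\vt\,r^{\gamma-2}|B|_2\big),\label{eq:op1}\\
\cP(Gk)&\le r^{-2}G\,\big(-ck+Cr|k'|+Cr^2|k''|\big).\label{eq:op2}
\end{align}

For $|y_0-y_*|\ge e/4$, let $Y_0,\alpha_0,\Lambda_0,\rho_0$ be the values of $Y,\alpha,\Lambda,\rho$ at $(0,y_0)$. Fix $c_1\in(0,1/2)$ so that $c_1Y_0\le|y_0-y_*|/2$ for all such $y_0$, and put
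\[
\Pi(y_0):=\Sigma\cap\{|y-y_0|\le c_1Y_0,\ r\le\rho(y)\}.
\]
This set avoids $K_8$. Its \emph{lateral boundary} is the part where $r=\rho(y)$.

\begin{lemma}\label{lem:tube}
Let $\cP$ be a nearby operator and let $|y_0-y_*|\ge e/4$.
\begin{enumerate}
\item[\textup{(i)}] For a large constant $C_1$, the functions $\Gamma_\pm:=r^\gamma\pm C_1\Lambda_0G$ satisfy $\pm\cP\Gamma_\pm\le0$ and $\Gamma_+\lesssim r^\gamma$ on $\Pi(y_0)$.
\item[\textup{(ii)}] If $\cP v\ge0$ on $\Pi(y_0)$ and $v\le0$ on the lateral boundary, then
\[
r^{-\gamma}v\le\alpha_0^{10}\sup_{\Pi(y_0)}r^{-\gamma}v_+\qquad\text{on }\Pi(y_0)\cap\{|y-y_0|\le\rho_0\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
On $\Pi(y_0)$ we have $\Lambda_0\lesssim r\lesssim\rho_0$, and hence $\vt\lesssim\Lambda_0/r$. So (i) follows from \eqref{eq:op1} and \eqref{eq:op2}.

By \eqref{eq:op2}, the function $G\cosh(c_2(y-y_0)/\rho_0)$ is a positive strict supersolution for a small constant $c_2$. Thus a positive maximum of the quotient of $v$ by this function is attained where $|y-y_0|=c_1Y_0$. There the hyperbolic cosine is at least $\frac12\exp(c_1c_2\alpha_0^{-\eta})$. On the other hand, $r^{-\gamma}G\approx1/r$ varies over $\Pi(y_0)$ by a factor of at most $C/\alpha_0$. This proves (ii) for small $\delta$.
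\end{proof}

Suppose that $\cP v=0$, and let $M_0$ be the supremum of $r^{-\gamma}v_+$ on the lateral boundary. Applying (ii) to $v-M_0\Gamma_+$ gives
\begin{equation}\label{eq:tube}
r^{-\gamma}v\le CM_0+\alpha_0^{10}\sup_{\Pi(y_0)}r^{-\gamma}v_+\qquad\text{on }\Pi(y_0)\cap\{y=y_0\}.
\end{equation}

\subsection{Regularity near the axis}
Let $\psi:=-\langle N,\mathbf e_y\rangle$. It is a Jacobi field on the regular part of $\Sigma$. Put
\[
Q:=\{|y-y_*|\le2e,\ r\le2\rho(y_*)\}.
\]

\begin{proposition}\label{prop:smooth}
The hypersurface $\Sigma$ is smooth, stable and connected. Moreover:
\begin{enumerate}
\item[\textup{(P4)}] $\psi>0$ on $\Sigma\cap Q$, and $\psi\approx\eps r^\gamma$ on $\Sigma\cap\{|y-y_*|\le3e,\ r\le4\rho\}\setminus K_4$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: The estimate for $\psi$.} Where $\rho_1/2\le r\le4\rho$ and $|y-y_*|\le5e$, (P1) and \eqref{eq:P} give
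\[
\psi=(1+o(1))\,r\,\partial_yT=\eps r^\gamma\big(P'+o(1)\big)\approx\eps r^\gamma .
\]
Now let $e/4\le|y_0-y_*|\le3e$. The estimate just proved holds on the lateral boundary of $\Pi(y_0)$, and $r^{-\gamma}|\psi|\le1$ on $\Pi(y_0)$. So \eqref{eq:tube} gives $\psi\lesssim\eps r^\gamma$ at height $y_0$.

For the lower bound, apply Lemma~\ref{lem:tube}(ii) to $-\psi$ and to $c\eps\Gamma_--\psi$. For $|y-y_0|\le\rho_0$ we obtain
\[
\psi\ge c\,\eps\max\{\Gamma_-,0\}-C\eps^{10}r^\gamma .
\]
Hence $\psi\gtrsim\eps r^\gamma$ where $r\ge C_2\Lambda_0$, for a large constant $C_2$. After dilation by $1/\Lambda_0$, the part of $\Sigma$ with $r,|y-y_0|\le3C_2\Lambda_0$ is smoothly close to a connected piece of a level set $\{h=P_0\}$ with $|P_0|\approx1$. On this piece, $\psi+C\eps^{10}\Lambda_0^\gamma$ is nonnegative and solves the Jacobi equation up to an error $O(\eps^{10}\Lambda_0^\gamma)$. Harnack's inequality extends the lower bound to $r\le C_2\Lambda_0$.

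\smallskip
\textit{Step 2: Sliding.} Consider a connected set of vectors $\xi$ with $(\overline E+\xi)\cap\partial Q\subset E$. We claim that if
\begin{equation}\label{eq:slide}
(\overline E+\xi)\cap Q\subset E
\end{equation}
holds for one of them, then it holds for all. The condition is open. If it failed at a limit vector $\xi$, then $\Sigma+\xi$ would touch $\Sigma$ from one side in the interior of $Q$. By (F3), the maximum principle and unique continuation, a whole component of the regular part of $\Sigma\cap\operatorname{int}Q$ would lie in $\Sigma+\xi$. The closure of this component meets $\partial Q$, since there are no compactly supported stationary varifolds. This is a contradiction.

By Step~1, the vectors $\lambda\mathbf e_y$ with $0<\lambda\le e/8$ satisfy the condition on $\partial Q$. So do the vectors $\lambda(\mathbf e_y+\zeta)$ with $0<\lambda\le\lambda_0$ and $|\zeta|\le\lambda_0$, for some $\lambda_0>0$ depending on $E$. By (P2) and \eqref{eq:P}, inclusion \eqref{eq:slide} holds for $\xi=(e/8)\mathbf e_y$. So it holds for all these vectors. Therefore $\Sigma\cap Q$ is a Lipschitz graph in the $y$-direction. Being minimal, it is smooth, and $\psi>0$ on it.

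\smallskip
\textit{Step 3: Conclusion.} With (P3), this shows that $\Sigma$ is smooth. It is stable because it does not touch the obstacles. By (P1), $\Sigma\cap\cA$ is connected. On a component of $\Sigma$ disjoint from $\cA$, the function $r^2-y^2$ would attain a maximum. This is impossible, since $\Delta_\Sigma(r^2-y^2)=40-4|\nabla_\Sigma y|^2>0$.
\end{proof}

\subsection{The maximum principle at infinity}

\begin{definition}
A connected smooth minimal boundary $\Sigma=\partial E$ is \emph{tame} for the data $(\eps,w,t)$ if it satisfies (P1)--(P4). We allow the constants and the $o(1)$ terms to be worse by a fixed factor, and the numerical factors that define the regions to change by one percent.
\end{definition}

This slack makes tameness stable under small changes of $\tau$. It does not affect the next proof, which uses (P1)--(P4) only well inside those regions. Put
\[
b:=b_{1/20,\,1}\approx Z^{-1/20}s^{-1}.
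\]

\begin{proposition}\label{prop:max}
Let $\Sigma$ be tame.
\begin{enumerate}
\item[\textup{(a)}] Let $Jv=0$ on $\Sigma$, with $v=O(r^\gamma Z^3)$ at infinity. If $v_+/(r^\gamma b)\to0$ at infinity in $\cA$, then $v\le0$.
\item[\textup{(b)}] Let $\Sigma'$ be tame for the same data, with graph function $T'$. If $r|T-T'|/(r^\gamma b)\to0$ at infinity in $\cA$, then $\Sigma'=\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both parts together. In (b), let $v$ be the signed distance to $\Sigma'=\partial E'$, positive outside $E'$, restricted to $\Sigma$. By (P1)--(P3), away from $K_8$ the two hypersurfaces are graphs over one another, with scale-invariant norm at most $\min\{C\vt,o(1)\}$. Subtracting their equations gives $\cP v=0$ for a nearby operator $\cP$. Also $|v|\lesssim r\vt=\eps r^\gamma Z^3$. In (a), let $\cP=J$.

Let $W(y):=Y^{-1/20}\alpha_y^{-\eta}$. Then
\begin{equation}\label{eq:bW}
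b\approx W\ \text{ on }\{r=\rho\},\qquad b\approx\alpha_y^{-\eta}W\ \text{ on }\{r=\rho_1\}.
\end{equation}
Let $m(y)$ be the supremum of $r^{-\gamma}v_+$ over the points of $\Sigma\cap\{r\le\rho\}$ at height $y$. Define
\[
\mathcal N:=\sup_{\Sigma\cap\cA}\frac{v_+}{r^\gamma b}<\infty,\qquad \mathcal M:=\sup_{|y-y_*|\ge e}\frac{m(y)}{W(y)}.
\]

\smallskip
\textit{Step 1: The tube.} By \eqref{eq:tube} and \eqref{eq:bW},
\begin{equation}\label{eq:m}
m(y_0)\le C\mathcal N\,W(y_0)+\alpha_0^{10}\sup_{|y-y_0|\le c_1Y_0}m(y)\qquad\text{for }|y_0-y_*|\ge e .
\end{equation}
Since $m=O(Y^3)$ and $\alpha_y^{10}=O(Y^{-22})$, it follows that $\mathcal M<\infty$.

\smallskip
\textit{Step 2: The part near $(0,y_*)$.} Let $\Sigma_*:=\Sigma\cap\{|y-y_*|\le e,\ r\le\rho\}\subset Q$. We define a function $z$ on $\Sigma_*$ that attains its maximum on $\partial\Sigma_*$.

In (a), let $z=v/\psi$, the quotient of a Jacobi field by a positive one. In (b), by (P2), (P4) and \eqref{eq:P}, for each $X\in\Sigma_*$ there is a unique $z(X)=o(1)$ with $X+z(X)\mathbf e_y\in\Sigma'\cap Q$. This $z$ is the difference of two solutions of the minimal surface equation.

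At points of $\Sigma_*$ with $r\ge\rho_1$ or $|y-y_*|\ge e/2$, we have
\begin{equation}\label{eq:vz}
v_+\approx\eps r^\gamma z_+ .
\end{equation}
In (a), this is (P4). In (b), the vertical segment from $X$ to $X+z(X)\mathbf e_y$ stays within distance $o(1)r$ of $\Sigma'$, by (P2). Along it, the signed distance to $\Sigma'$ decreases in $y$ at a rate $\approx\eps r^\gamma$, by (P4) for $\Sigma'$. This gives \eqref{eq:vz}.

On $\partial\Sigma_*$ we have $r^{-\gamma}v\lesssim(\mathcal N+\mathcal M)W(y_*)$. So \eqref{eq:vz} and the maximum principle for $z$ give
\begin{equation}\label{eq:core}
r^{-\gamma}v\lesssim(\mathcal N+\mathcal M)W\qquad\text{on }\Sigma_*\cap\big(\cA\cup\{|y-y_*|\ge e/2\}\big).
\end{equation}

\smallskip
\textit{Step 3: The outer region.} The supremum in \eqref{eq:m} involves only heights with $|y-y_*|\ge e/2$. Thus \eqref{eq:m} and \eqref{eq:core} give $\mathcal M\le C\mathcal N+C\eps^{10}(\mathcal N+\mathcal M)$, and hence $\mathcal M\lesssim\mathcal N$. By \eqref{eq:bW} and \eqref{eq:core},
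\[
\frac{v}{r^\gamma b}\le C\eps^\eta\mathcal N\le\frac{\mathcal N}2\qquad\text{on }\Sigma\cap\partial\cA .
\]
If $\mathcal N>0$, the supremum defining $\mathcal N$ is therefore attained in the interior of $\Sigma\cap\cA$. This is impossible, because $\cP(r^\gamma b)<0$ there by \eqref{eq:op1} and Lemma~\ref{lem:b}. So $\mathcal N=\mathcal M=0$ and $z\le0$, which proves (a).

In (b), the same argument applies to $-v$. Hence $\Sigma$ and $\Sigma'$ agree in $\cA$, and they agree everywhere by unique continuation.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

Fix $\delta$ small enough for the results above. For each $\tau\in\R$, choose a set as in Proposition~\ref{prop:min} and undo the dilation of \S\ref{subsec:norm}. Call the result $E_\tau$, and let $L_\tau:=\partial E_\tau$.

\subsection{Smooth dependence on $\tau$}

\begin{proposition}\label{prop:family}
For $\tau$ near any given $\tau_0$, the hypersurface $L_\tau$ is the normal graph over $L_{\tau_0}$ of a function that depends smoothly on $\tau$. Its $\tau$-derivative at $\tau_0$ is positive everywhere.
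\end{proposition}

\begin{proof}
Work in the normalization of $\tau_0$, with data $(\eps,w,t)$, and let $\Sigma$ be the normalized $L_{\tau_0}$. Constants may now depend on $\delta$ and $\tau_0$. Outside a compact set, $\Sigma$ has bounded geometry at scale $r$, and $r\gtrsim Z^{3/d}$.

\smallskip
\textit{Step 1: A supersolution at infinity.} Let $\kappa_1:=1-3/d=0.42\ldots$. Let $\Gamma$ be a smooth positive function on $\Sigma$ such that, outside a compact set,
\[
\Gamma=r^\gamma Z^{-\kappa_1}+c_0Z^{1-\kappa_1}G\approx r^\gamma\vt^{1/d}.
\]
Where $\vt$ is small we have $\Gamma=r^\gamma b_{\kappa_1,1}$, and we use \eqref{eq:op1} and Lemma~\ref{lem:b}. Elsewhere $s\to0$ at infinity, so the first term and the derivatives of $Z$ are negligible, and we use \eqref{eq:op2}. In both cases
\[
J\Gamma\le-c\,r^{-2}\Gamma\qquad\text{outside a compact set }\Sigma_0 .
\]
Note that $\Gamma\lesssim r^\gamma$ at infinity, and $\Gamma/(r^\gamma b)\approx Z^{1/20-\kappa_1}\to0$.

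\smallskip
\textit{Step 2: The linear problem.} Let $\mathcal X$ and $\mathcal Y$ be the spaces $C^{2,1/2}$ and $C^{0,1/2}$ on $\Sigma$, with norms taken at scale $1+r$ and weights $\Gamma$ and $(1+r)^{-2}\Gamma$. We claim that $J\colon\mathcal X\to\mathcal Y$ is an isomorphism. It is injective by Proposition~\ref{prop:max}(a).

Since $\Sigma$ is stable, connected and noncompact, its compact domains are strictly stable. Given $F\in\mathcal Y$, solve $Ju_i=F$ with zero boundary values on an exhaustion. By Step~1,
\[
|u_i|\le C\Big(\|F\|+\sup_{\Sigma_0}|u_i|\Big)\Gamma .
\]
If $\sup_{\Sigma_0}|u_i|$ were unbounded, normalized solutions would subconverge to a nonzero element of the kernel. So a subsequence of the $u_i$ converges to a solution, which lies in $\mathcal X$ by Schauder estimates. This proves the claim.

Let $\varphi_0$ be a smooth function equal to $r^\gamma$ outside a compact set. Comparison with $\C\times\R$, as in \eqref{eq:op1}, shows that $J\varphi_0\in\mathcal Y$. So there is a Jacobi field $\varphi\in\varphi_0+\mathcal X$. It is positive near infinity in $\cA$, where $\vt\to0$. By Proposition~\ref{prop:max}(a) applied to $-\varphi$, and the strong maximum principle, $\varphi>0$ on $\Sigma$.

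\smallskip
\textit{Step 3: A local family.} The normal graph of a function $u$ is minimal if and only if $Ju+\mathcal Q(u)=0$, where $\mathcal Q$ vanishes to second order. If $u$ is $O(r^\gamma)$ in the scaled $C^{2,1/2}$ norm, then $\mathcal Q(u)$ is $O(r^{2\gamma-3})$ in the scaled $C^{0,1/2}$ norm, and $r^{2\gamma-3}\lesssim r^{-2}\Gamma$ at infinity. By the implicit function theorem there is a smooth curve $\lambda\mapsto u_\lambda\in\mathcal X$, with $u_\lambda=O(\lambda^2)$, such that the normal graph $\Sigma^\lambda$ of $\lambda\varphi+u_\lambda$ is minimal.

\smallskip
\textit{Step 4: Identification.} Let $\tau$ be close to $\tau_0$. In the present normalization, $L_\tau$ becomes a hypersurface $\Sigma'$ with data $(\eps,w,t')$, where $t'-t$ is a fixed positive multiple of $\tau-\tau_0$. Put $\lambda:=\eps(t'-t)$.

Both $\Sigma'$ and $\Sigma^\lambda$ are tame for $(\eps,w,t)$ when $|\tau-\tau_0|$ is small. Indeed, the two normalizations differ by a dilation close to the identity. Changing $t$ to $t'$, or $\Sigma$ to $\Sigma^\lambda$, changes the scale-invariant quantities in (P1)--(P4) by $O(|\lambda|Z^{-3}\vt)$ outside a compact set, and by $O(|\lambda|)$ on it.

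Let $T$, $T'$ and $T^\lambda$ be the graph functions of $\Sigma$, $\Sigma'$ and $\Sigma^\lambda$. Near infinity in $\cA$, the construction of $\Sigma^\lambda$ gives
\[
r(T^\lambda-T)=\lambda r^\gamma+O(\Gamma),
\]
while \eqref{eq:asym} and Lemma~\ref{lem:U} give
\[
r(T'-T)=\lambda r^\gamma+O(\Gamma)+O(r^\gamma Z^{-\kappa}s^{-8}).
\]
In $\cA$ we have $s\gtrsim Z^{-2\eta(d-3)}$. Therefore
\[
\frac{Z^{-\kappa}s^{-8}}b\lesssim Z^{-\kappa+1/20+14\eta(d-3)}\le Z^{-1/30}.
\]
Proposition~\ref{prop:max}(b) now gives $\Sigma'=\Sigma^\lambda$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:family}, the hypersurfaces $L_\tau$ move smoothly, with positive normal speed. So the sets $E_\tau$ increase strictly and the $L_\tau$ are pairwise disjoint.

Fix a point of $\R^{21}$ and let $\tau\to\pm\infty$. In normalized coordinates this point has $|X|=O(1/\ell)$. So it eventually lies in $\{r\le\rho\}$, and it satisfies $h/\eps=O(\ell^{-3})$ and $P\to\pm1$. By (P2), it belongs to $E_\tau$ for large positive $\tau$, and not to $\overline{E_\tau}$ for large negative $\tau$. Hence every point $X$ lies on exactly one leaf $L_\tau$. Define $\Phi_\delta(X):=\tau$.

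By Proposition~\ref{prop:family}, elliptic regularity and the inverse function theorem, $\Phi_\delta$ is smooth and has no critical points. Its level sets are connected and minimal. The divergence-free unit field $N=\nabla\Phi_\delta/|\nabla\Phi_\delta|$ calibrates them, so they are area-minimizing.

For the remaining assertions, fix $\tau$ and a region $\{r\ge c|y|\}$ with $c$ small. By \eqref{eq:asym}, Lemma~\ref{lem:U} and Schauder estimates, near infinity in this region $L_\tau$ is the graph $\theta=\theta_0+T$ with
\begin{equation}\label{eq:final}
\Big|r^dT-\delta\Big(y^3-\frac{3r^2y}{D+2}+y\Big)\Big|_1=O\big(|X|^{6-d}\big),\qquad 6-d<1 .
\end{equation}
Since $d>4$, the distance from $L_\tau$ to $\C\times\R$ tends to $0$ there, and $N$ tends to the unit normal $N_\C$ of the cone. On the link of $\C$ we have $\Delta N_\C=-54N_\C$, and $\C$ is not invariant under any translation. So for $0\ne\xi'\in\R^{20}$, the function $\langle N_\C,\xi'\rangle$ has mean zero on the link and is not identically zero. Thus it changes sign.

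Let $\xi=(\xi',\xi'')\ne0$. If $\xi'\ne0$, then (i) and (ii) follow by going to infinity along rays of $\C$ on which $\langle N_\C,\xi'\rangle$ has opposite signs. Suppose that $\xi'=0$. By \eqref{eq:final}, $\partial_yT$ is negative on arbitrarily long vertical segments far out near $\{y=0\}$, and positive on such segments near $\{y=r\}$. This gives (i) and (ii) in this case as well.

Finally, suppose that a similarity maps the foliation of $\Phi_\delta$ to that of $\Phi_{\delta'}$. Its linear part preserves the common tangent cone at infinity $\C\times\R$. Its translation part is parallel to the axis, because the leaves approach $\C\times\R$ in distance. Now compare the expansions \eqref{eq:final}. The absence of a quadratic term forces the translation to vanish. The ratio of the linear term to the cubic term forces the dilation factor to be $1$. The cubic terms then give $\delta=\delta'$, which proves (iii).
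\end{proof}

\end{document}
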